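\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=2cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Example}[Lemma]{Example}
\newtheorem{Remark}[Lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cG}{\mathscr{G}}

\begin{document}
\title{\textbf{A Sharp Stroock--Varadhan Theorem\\ for Path-Dependent Diffusions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how much continuity a bounded, uniformly elliptic, path-dependent diffusion coefficient needs in order to define a unique diffusion process. Uniqueness in law holds for all coefficients with a given concave modulus of continuity $\omega$ in the maximum norm if and only if $\int_0^1 s\,\omega(s)^{-4}\,ds=\infty$. In particular, it holds for the H\"older exponent $1/2$ and fails for every smaller one, so the Stroock--Varadhan theorem does not extend to path space. When the integral diverges, the path process is Feller and semilinear parabolic path-dependent PDEs have unique continuous mild solutions. When it converges, we construct a one-dimensional coefficient, arbitrarily close to a constant, that admits two mutually singular solutions and no Feller process.
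\end{abstract}

\section{Introduction}

Mild solutions to semilinear parabolic path-dependent partial differential equations (PPDEs) are defined by means of a Markov process on a space of paths. Kalinin~\cite{Kalinin} solves the corresponding Markovian integral equations for a given process and obtains continuous solutions if this process is Feller. Kalinin and Schied~\cite{KalininSchied} relate them to viscosity solutions, a notion introduced for PPDEs in~\cite{EKTZ}. An equation, however, supplies only coefficients, and one has to know whether these determine a process. If they depend on the present state alone, the answer is the theorem of Stroock and Varadhan~\cite[Chapter 7]{SV}: for bounded coefficients, ellipticity and continuity of the diffusion matrix suffice. In this paper we find the statement that takes the place of this theorem on path space.

Let $T>0$, $d\in\mathbb{N}$, and $S:=C([0,T],\R^d)$. To the PPDE
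\begin{equation}\label{PPDE}\tag{P}
\partial_t u+\tfrac12\operatorname{tr}(a\,\partial_{xx}u)+b\cdot\partial_x u=f(t,x,u),\qquad u(T,x)=g(x),
\end{equation}
with derivatives in the sense of Dupire~\cite{Dupire}, belongs the stochastic equation
\begin{equation}\label{SDE}\tag{E}
dX(t)=b(t,X)\,dt+a(t,X)^{1/2}\,dW(t).
\end{equation}
Here $a(t,x)$ and $b(t,x)$ are bounded and depend on the path $x\in S$ up to time $t$. The matrix $a$ is uniformly elliptic and has a modulus of continuity $\omega$ with respect to the maximum norm. We prove that uniqueness in law holds for all such equations if and only if
\begin{equation}\label{C}\tag{C}
\int_0^1\frac{s}{\omega(s)^4}\,ds=\infty.
\end{equation}
The same condition decides whether a Feller process always exists, and whether \eqref{PPDE} always has a continuous mild solution. It is a criterion for the class of all coefficients with modulus $\omega$. An individual rougher coefficient may of course be well-behaved.

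Let us recall what is known about \eqref{SDE}. Weak existence for continuous coefficients and uniqueness for Lipschitz coefficients are classical, see It\^o and Nisio~\cite{ItoNisio} and~\cite[Section 6.1]{SV}. Frikha and Li~\cite{FrikhaLi} obtain uniqueness in law for H\"older coefficients that depend on the past through particular functionals, such as the running maximum or a local time. The closest result is due to Kulik and Scheutzow~\cite{KS}. For non-degenerate delay equations with arbitrary dependence on the past, they prove uniqueness in law when the diffusion coefficient is H\"older continuous with an exponent strictly greater than $1/2$. We know of no earlier result for general path dependence at the exponent $1/2$, and of no earlier counterexample below it.

The following heuristic explains the fourth power in \eqref{C}. A change of the variance by $\eps$ can be detected from increments of mesh $h$ after a time of order $h/\eps^2$, and it can be concealed by moving the path by $\delta=\eps\sqrt h$. An observer who sees the path with accuracy $\delta$ thus needs the time $\delta^2/\eps^4$. A coefficient with modulus $\omega$ can answer such an observation by a change of size $\omega(\delta)$. Information can therefore travel from infinitely fine scales to a macroscopic one in finite time when the sum of $\delta^2/\omega(\delta)^4$ over geometric scales is finite.

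Our uniqueness proof starts, as in~\cite{KS} and in the asymptotic couplings of~\cite{HMS}, with a drift that keeps two processes together and is removed by Girsanov's theorem. In~\cite{KS} the cost of this drift tends to zero with the scale, whereas under \eqref{C} it may tend to infinity. The new step is to split off a common part of the two laws and to show that \emph{what remains is again close to an approximate solution}, one scale coarser. This leads to a recursion that can be iterated through all scales. For the counterexample, we pass a sign from scale to scale through the quadratic variation. To reach the exact condition, transmission errors must be corrected at the expense of only a constant factor in time. For identical noisy links this is possible by Rajagopalan and Schulman~\cite{RS}. We adapt the hierarchical majority scheme of Ling and Scarlett~\cite{LS} to links of arbitrary speeds.

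\medskip
Section~\ref{sec:prelim} fixes the setting and ends with the main results in Section~\ref{sec:main}. The tools are developed in Section~\ref{sec:approach}. There, Section~\ref{sec:compare} contains the recursion for approximate solutions, Section~\ref{sec:read} shows how to read signals from the quadratic variation, and Section~\ref{sec:relay} provides the error correction. The proofs are completed in Section~\ref{sec:proofs}.

\section{Preliminaries and main results}\label{sec:prelim}

We write $|\cdot|$ for the Euclidean norm of vectors and the Frobenius norm of matrices, $\mathbb{I}_d$ for the identity matrix, and $P[F]$ for the integral of $F$ with respect to $P$.

\subsection{Paths, moduli, and coefficients}

Let $\|\cdot\|$ be the maximum norm on $S$, let $X$ be the coordinate process, and let $(\cF_t)$ be its natural filtration. A superscript denotes stopping, so that $x^t=x(\cdot\wedge t)$. Continuity on $[0,T]\times S$ refers to the pseudometric
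\[
d_S((r,x),(s,y)):=|r-s|+\|x^r-y^s\|.
\]
A \emph{modulus} is a continuous, concave, non-decreasing function $\omega:\R_+\to\R_+$ that vanishes exactly at $0$. By concavity, $\omega(s)/s$ is non-increasing.

\begin{Definition}
\begin{enumerate}[(i)]
\item A \emph{diffusion coefficient with modulus $\omega$} is a product measurable map $a$ from $[0,T]\times S$ to the symmetric $d\times d$ matrices such that, for some $\Lambda\geq1$,
\[
\Lambda^{-1}\mathbb{I}_d\leq a(t,x)\leq\Lambda\mathbb{I}_d\quad\text{and}\quad |a(t,x)-a(t,y)|\leq\omega(\|x^t-y^t\|)
\]
for all $t\in[0,T]$ and $x,y\in S$.
\item A \emph{drift} is a bounded product measurable map $b:[0,T]\times S\to\R^d$ with $b(t,x)=b(t,x^t)$.
\end{enumerate}
\end{Definition}

\subsection{The martingale problem}

\begin{Definition}
Let $(r,x)\in[0,T]\times S$ and let $P$ be a probability measure on $S$ with $X^r=x^r$ a.s.
\begin{enumerate}[(i)]
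\item $P$ is a \emph{solution for $(a,b)$ from $(r,x)$} if $X-\int_r^\cdot b(t,X)\,dt$ is a martingale on $[r,T]$ with quadratic variation $\int_r^\cdot a(t,X)\,dt$.
\item For $\eps>0$, we call $P$ an \emph{$\eps$-approximate solution from $(r,x)$} if $X$ is a martingale on $[r,T]$ whose quadratic variation is absolutely continuous and satisfies
\begin{equation}\label{approx}
\big|\tfrac{d}{dt}\langle X\rangle(t)-a(t,X)\big|\leq\eps\quad\text{for a.e.~$t\in[r,T]$, a.s.}
\end{equation}
The set of these measures is denoted by $\cP(r,x,\eps)$.
\end{enumerate}
\end{Definition}

The solutions in (i) are the laws of the weak solutions to \eqref{SDE} on $[r,T]$ with initial path $x^r$. We use four standard facts, for which we refer to~\cite[Sections 1.2, 1.4, 6.1, and 6.4]{SV}.
\begin{enumerate}
\item[(M1)] There is a solution for $(a,0)$ from every $(r,x)$.
\item[(M2)] The Girsanov transformation is a bijection between the solutions for $(a,0)$ and for $(a,b)$ from $(r,x)$.
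\item[(M3)] Let $b(t,\cdot)$ be continuous for all $t$, let $a_n\to a$ uniformly, and let $(r_n,x_n)\to(r,x)$. Any sequence of solutions for $(a_n,b)$ from $(r_n,x_n)$ is tight, and its limit points are solutions for $(a,b)$ from $(r,x)$.
\item[(M4)] If $P$ is a solution from $(r,x)$ and $s\geq r$, then its conditional law given $\cF_s$ is a.s.~a solution from $(s,X)$. Likewise, let $\xi$ be a continuous process adapted to some filtration $(\cG_t)$ and let $\tau\leq T$ be a stopping time. If $\xi-\xi^\tau$ is a martingale and $\xi$ satisfies \eqref{approx} on $[\tau,T]$, then the conditional law of $\xi$ given $\cG_\tau$ lies a.s.~in $\cP(\tau,\xi,\eps)$.
\end{enumerate}

\subsection{Path-dependent diffusions and mild solutions}\label{sec:mild}

A \emph{diffusion} for $(a,b)$ is a Borel measurable family $(P_{r,x})$ of solutions such that $P_{s,X}$ is a conditional law of $P_{r,x}$ given $\cF_s$ whenever $r\leq s$. The path process $(X^t)$ is then a consistent progressive Markov process in the sense of~\cite{Kalinin}. The diffusion is \emph{Feller} if $(r,x)\mapsto P_{r,x}[\varphi(X^t)]$ is continuous on $[0,t]\times S$ for every $t$ and every bounded continuous $\varphi:S\to\R$.

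We call $(f,g)$ \emph{regular data} if $g:S\to\R^k$ is bounded and continuous, and $f:[0,T]\times S\times\R^k\to\R^k$ is continuous and uniformly Lipschitz in its last variable, with $f(\cdot,\cdot,0)$ bounded. A \emph{mild solution} to \eqref{PPDE} is a bounded Borel map $u:[0,T]\times S\to\R^k$ such that, for some diffusion for $(a,b)$,
\begin{equation}\label{MIE}
u(r,x)=P_{r,x}\bigg[g(X)-\int_r^T f(s,X^s,u(s,X^s))\,ds\bigg]\quad\text{for all $(r,x)$.}
\end{equation}
For a fixed diffusion and regular data, \eqref{MIE} has exactly one bounded Borel solution, and it is continuous if the diffusion is Feller~\cite[Theorem 2.9 and Proposition 2.10]{Kalinin}.

\subsection{The main results}\label{sec:main}

We start with the sufficiency of \eqref{C}, which holds in every dimension.

\begin{Theorem}\label{thm:unique}
Let $\omega$ satisfy \eqref{C}, let $a$ be a diffusion coefficient with modulus $\omega$, and let $b$ be a drift. Then there is exactly one solution $P_{r,x}$ for $(a,b)$ from each $(r,x)\in[0,T]\times S$. If $b(t,\cdot)$ is continuous for all $t$, then $(P_{r,x})$ is a Feller diffusion.
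\end{Theorem}

The condition is necessary already in one dimension, without drift, and for coefficients that are almost constant.

\begin{Theorem}\label{thm:nonunique}
Let $\omega$ be a modulus that violates \eqref{C}, let $d=1$, and let $\eta\in(0,1/2)$. There is a uniformly continuous diffusion coefficient $a:[0,T]\times S\to[1-\eta,1+\eta]$ with modulus $\omega$ that has the following properties.
\begin{enumerate}[(i)]
\item There are two solutions for $(a,0)$ from $(0,0)$ that are mutually singular on $\cF_t$ for every $t>0$.
\item For $r>0$, the solution $P_{r,x}$ for $(a,0)$ from $(r,x)$ is unique. There is a bounded Lipschitz function $g:S\to\R$ such that $P_{r,x}[g]$ has no limit as $(r,x)\to(0,0)$ with $r>0$.
\end{enumerate}
\end{Theorem}

Together, the theorems tell us when the theory of mild solutions can be based on the coefficients alone.

\begin{Corollary}\label{cor}
For a modulus $\omega$, each of the following statements is equivalent to \eqref{C}. In each of them $d$ is arbitrary, $a$ ranges over the diffusion coefficients with modulus $\omega$, and $b$ ranges over the drifts that are continuous in the path.
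\begin{enumerate}[(i)]
\item For all $(a,b)$, the solution from every $(r,x)$ is unique.
\item For all $(a,b)$, there is a Feller diffusion.
\item For all $(a,b)$ and all regular data, \eqref{PPDE} has a continuous mild solution.
\end{enumerate}
If \eqref{C} holds, then the solution in (iii) is the only mild solution.
\end{Corollary}

\begin{Example}
For $\omega(s)=Ls^\nu$ with $L>0$ and $\nu\in(0,1]$, condition \eqref{C} means $\nu\geq1/2$. If $\omega(s)=\sqrt s\,(\log(1/s))^\nu$ near $0$, it means $\nu\leq1/4$. In Remark~\ref{rem:delay} we transfer the counterexample to autonomous delay equations, so that the threshold $1/2$ is also sharp in the setting of~\cite{KS}.
\end{Example}

\section{Approach to the main results}\label{sec:approach}

\subsection{Comparison of approximate solutions}\label{sec:compare}

In this section, $a$ is a diffusion coefficient whose modulus $\omega$ is strictly increasing and satisfies $\omega(s)\geq s$. We fix a $1$-Lipschitz function $F:S\to[0,1]$ and set
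\[
\gamma(s,\eps):=\sup\big\{P_1[F]-P_2[F]\;\big|\;r\in[s,T],\ x\in S,\ P_1,P_2\in\cP(r,x,\eps)\big\}
\]
for $s\leq T$, and $\gamma(s,\eps):=0$ for $s>T$. Then $0\leq\gamma\leq1$, $\gamma(T,\eps)=0$, and $\gamma$ is non-increasing in $s$ and non-decreasing in $\eps$.

The letter $C$ denotes constants that depend only on $d$ and $\Lambda$. The number $\eps_*\in(0,1)$ has the same dependence and will be decreased finitely many times. We fix $\eps\in(0,\eps_*]$ and put $\delta:=\omega^{-1}(\eps)\leq\eps$.

For positive semidefinite matrices $p,q$ with $q\geq\Lambda^{-1/2}\mathbb{I}_d$, we have
\begin{equation}\label{sqrt}
|p-q|\leq\sqrt\Lambda\,|p^2-q^2|,
\end{equation}
as one sees by pairing $p^2-q^2=p(p-q)+(p-q)q$ with $p-q$. Hence $\sigma:=a^{1/2}$ has modulus $\sqrt\Lambda\,\omega$. Define a matrix $\bar\sigma$ by
\[
\bar\sigma_{jk}(t,x):=\inf_{y\in S}\big(\sigma_{jk}(t,y)+\sqrt\Lambda\,\eps\delta^{-1}\|x^t-y^t\|\big).
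\]
It depends only on $(t,x^t)$, it is Lipschitz in $x$ uniformly in $t$, and it is measurable because countably many $y$ suffice. From $\omega(s)\leq\eps+\eps s/\delta$ we get $|\bar\sigma-\sigma|\leq d\sqrt\Lambda\,\eps$. Thus $|\bar\sigma|+|\bar\sigma^{-1}|\leq C$ if $\eps_*$ is small.

Next, let $C_1:=(d+2)\sqrt\Lambda$ and $m:=6C_1^2+1$. For $y\in\R^d$ put $\rho(y):=1-|y|^2/\delta^2$ and
\[
\beta(y):=\frac{m\eps^2}{\delta^2}\,\frac{y}{\rho(y)}\quad\text{if $\rho(y)\geq\eps$.}
\]
By composing with the projection onto the ball $\{\rho\geq\eps\}$, we extend $\beta$ to a Lipschitz map on $\R^d$ with $|\beta|\leq m\eps/\delta$. This drift will tie one auxiliary process to two approximate solutions at once.

\begin{Lemma}\label{lem:couple}
Let $P_1,P_2\in\cP(r,x,\eps)$. There are a filtered probability space $(\Omega,(\cG_t),Q)$, probability measures $Q_1,Q_2$ equivalent to $Q$, and continuous adapted processes $X_1,X_2,Y$ that agree with $x$ on $[0,r]$, such that the following holds for $i=1,2$ with $D_i:=X_i-Y$.
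\begin{enumerate}[(i)]
\item Under $Q_i$, the process $X_i$ has law $P_i$.
\item There are a $(\cG_t)$-Brownian motion $W_i$ under $Q_i$ and a progressive positive definite $\alpha_i$ with $|\alpha_i^2-a(t,X_i)|\leq\eps$ such that, on $[r,T]$,
\begin{equation}\label{pair}
dX_i=\alpha_i\,dW_i,\qquad dY=\bar\sigma(t,Y)\,dW_i+\beta(D_i)\,dt.
\end{equation}
\item With $\theta_i:=\bar\sigma(t,Y)^{-1}\beta(D_i)$, the density process $Z_i$ of $Q$ with respect to $Q_i$ satisfies $Z_i(r)=1$ and $dZ_i=-Z_i\,\theta_i\cdot dW_i$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We first work on $(S,P_i)$ with $X_i:=X$. Let $\alpha_i$ be the square root of a progressive version of $d\langle X\rangle/dt$. For small $\eps_*$ it is bounded and has a bounded inverse, and $W_i:=\int_r^\cdot\alpha_i^{-1}dX$ is a Brownian motion. The second equation in \eqref{pair} has Lipschitz coefficients and hence a unique solution $Y$ with $Y^r=x^r$. Since $\theta_i$ is bounded, $Z_i$ is a martingale, and $B:=W_i+\int_r^\cdot\theta_i\,dt$ is a Brownian motion under $Z_i(T)P_i$. As $dY=\bar\sigma(t,Y)\,dB$, we have $Y=\Phi(B)$, where the strong solution map $\Phi$ does not depend on $i$.

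Now we use the gluing construction of Yamada and Watanabe. Let $Q$ be the law of a triple $(X_1,X_2,B)$ in which $(X_i,B)$ has the same distribution as under $Z_i(T)P_i$, and $X_1,X_2$ are conditionally independent given $B$. Then $B$ is a Brownian motion in the augmented filtration $(\cG_t)$ of the triple~\cite[proof of Theorem IV.1.1]{IW}. Put $Y:=\Phi(B)$. The processes $\alpha_i$ and $\theta_i$ are functionals of $(X_i,B)$, so the identity $dX_i=\alpha_i(dB-\theta_i\,dt)$ persists. Let $Q_i$ have density
\[
\exp\bigg(\int_r^T\theta_i\cdot dB-\frac12\int_r^T|\theta_i|^2\,dt\bigg)=\frac1{Z_i(T)}
\]
with respect to $Q$. Then (i) holds, and Girsanov's theorem in $(\cG_t)$ gives (ii) and (iii).
\end{proof}

In the situation of the lemma, let $\tau_i$ be the first time $t\in[r,T]$ at which
\[
\rho(D_i(t))\leq\eps\quad\text{or}\quad|Z_i(t)-1|\geq\tfrac12\quad\text{or}\quad\int_r^t|\theta_i|^2\,ds\geq1,
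\]
with $\tau_i:=\infty$ if there is none, and set $\tau:=\tau_1\wedge\tau_2\wedge T$. With $\varphi_i:=\alpha_i-\bar\sigma(t,Y)$ we have $dD_i=\varphi_i\,dW_i-\beta(D_i)\,dt$. For $t\leq\tau_i$,
\begin{equation}\label{bounds}
\|X_i^t-Y^t\|\leq\delta,\qquad|\varphi_i|\leq C_1\eps,\qquad|\theta_i|\leq\frac{C\eps^2}{\delta\,\rho(D_i)}\leq\frac{C\eps}{\delta}.
\end{equation}
The second bound follows from \eqref{sqrt} by inserting $\sigma(t,X_i)$ and $\sigma(t,Y)$. We first show that $\tau$ does not come too early.

\begin{Lemma}\label{lem:time}
There is $c>0$, depending only on $d$ and $\Lambda$, such that $\vartheta:=c\,\delta^2/\eps^4$ satisfies $Q(\tau\geq(r+\vartheta)\wedge T)\geq1/2$.
\end{Lemma}

\begin{proof}
We fix $i$ and work under $Q_i$. The function $U:=\rho^{-2}$ has the derivatives
\[
\nabla U=4\delta^{-2}\rho^{-3}y,\qquad\nabla^2U=4\delta^{-2}\rho^{-3}\mathbb{I}_d+24\delta^{-4}\rho^{-4}yy^\top.
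\]
Since $|y|^2=\delta^2(1-\rho)$, It\^o's formula and \eqref{bounds} show that the drift of $U(D_i)$ before $\tau_i$ is at most
\[
\eps^2\delta^{-2}\rho^{-4}\big(12C_1^2-4m(1-\rho)\big)\leq\eps^2\delta^{-2}(C-U).
\]
For the last inequality, note that the bracket on the left is at most $-2$ if $\rho\leq1/2$, while $\rho^{-4}\leq16$ otherwise. With $t_1:=\tau_i\wedge(r+\vartheta)\wedge T$ we obtain
\[
Q_i\big[U(D_i(t_1))\big]+\eps^2\delta^{-2}\,Q_i\bigg[\int_r^{t_1}U(D_i)\,dt\bigg]\leq1+Cc\,\eps^{-2}.
\]
On $[r,t_1]$ we have $|\theta_i|^2\leq C\eps^4\delta^{-2}U(D_i)$ and $Z_i\leq3/2$. Therefore each of the quantities
\[
\eps^2\,Q_i\big[U(D_i(t_1))\big],\qquad Q_i\bigg[\int_r^{t_1}|\theta_i|^2\,dt\bigg],\qquad Q_i\big[|Z_i(t_1)-1|^2\big]
\]
is at most $C(\eps^2+c)$. By Markov's inequality, $Q_i(\tau_i=t_1)\leq C(\eps^2+c)$. Hence
\[
Q(\tau_i=t_1)\leq\tfrac32\,Q_i(\tau_i=t_1)\leq\tfrac14
\]
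if $c$ and $\eps_*$ are small. Summing over $i$ gives the claim.
\end{proof}

We shall write $Q_i$ as the average of the probability measures $Z_i(\tau)Q_i$ and $(2-Z_i(\tau))Q_i$. On $\cG_\tau$, the first of them equals $Q$ for both values of $i$. The next lemma deals with the second and is the main point of the argument.

\begin{Lemma}\label{lem:residual}
For $i=1,2$ there is $\hat P_i\in\cP(r,x,C\eps)$ such that
\[
\big|Q_i[(2-Z_i(\tau))F(X_i)]-\hat P_i[F]\big|\leq C\eps.
\]
\end{Lemma}

\begin{proof}
We omit the index $i$ from all processes. Put $\tilde Q:=(2-Z(\tau))Q_i$. On $[r,\tau]$, the process $\kappa:=Z/(2-Z)$ takes values in $[1/3,3]$, and
\[
d\kappa=v\cdot dW+e\,dt\quad\text{with}\quad|v|\leq C|\theta|,\quad|e|\leq C|\theta|^2.
\]
Since $d(2-Z)=(2-Z)\,\kappa\theta\cdot dW$ there, $\tilde W:=W-\int_r^{\cdot\wedge\tau}\kappa\theta\,dt$ is a Brownian motion under $\tilde Q$.

Under $\tilde Q$, the process $X$ has the drift $\kappa\alpha\theta$, which need not be small. We cancel its main part by a small displacement. Let $X':=X+(\kappa D)^\tau$. Then $X'$ agrees with $x$ on $[0,r]$ and $\|X'-X\|\leq3\delta$. On $[r,\tau]$, the product rule and $\beta(D)=\bar\sigma(t,Y)\theta$ give $dX'=\alpha'\,d\tilde W+\zeta\,dt$ with
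\[
\alpha':=\alpha+\kappa\varphi+Dv^\top,\qquad\zeta:=\kappa\big(\alpha'-\bar\sigma(t,Y)\big)\theta+eD+\varphi v.
\]
After $\tau$, the same equation holds with $\alpha':=\alpha$ and $\zeta:=0$. By \eqref{bounds}, we have $|D||\theta|\leq C\eps$ up to time $\tau$, and so
\[
|\alpha'-\alpha|\leq C\eps,\qquad|\zeta|\leq C\eps|\theta|\mathbf{1}_{[r,\tau]}.
\]
For small $\eps_*$, the inverse of $\alpha'$ is bounded by $C$. As $\int_r^\tau|\theta|^2dt\leq1$, it follows that $\int_r^T|(\alpha')^{-1}\zeta|^2dt\leq C\eps^2$.

Let $\hat Q$ be the Girsanov transform of $\tilde Q$ that removes the drift $\zeta$. Its density has variance at most $\exp(C\eps^2)-1$, so that
\[
\big|\tilde Q[F(X)]-\hat Q[F(X')]\big|\leq3\delta+C\eps\leq C\eps.
\]
Under $\hat Q$, the process $X'$ is a martingale on $[r,T]$, and
\[
|\alpha'(\alpha')^\top-a(t,X')|\leq C\eps+\eps+\omega(3\delta)\leq C\eps.
\]
We can therefore take for $\hat P_i$ the law of $X'$ under $\hat Q$.
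\end{proof}

\begin{Proposition}\label{prop:recursion}
There are $K\geq2$ and $c,\eps_*>0$, depending only on $d$ and $\Lambda$, such that
\[
\gamma(s,\eps)\leq\frac14\,\gamma\bigg(s+c\,\frac{\omega^{-1}(\eps)^2}{\eps^4},K\eps\bigg)+\frac34\,\gamma(s,K\eps)+K\eps
\]
for all $s\geq0$ and $\eps\in(0,\eps_*]$.
\end{Proposition}

\begin{proof}
We may assume $s<T$. Let $r\in[s,T]$ and $P_1,P_2\in\cP(r,x,\eps)$, and use the objects constructed above. With $G_i:=Q_i[F(X_i)\,|\,\cG_\tau]$ we have
\begin{equation}\label{split}
P_i[F]=\tfrac12\,Q[G_i]+\tfrac12\,Q_i[(2-Z_i(\tau))F(X_i)].
\end{equation}
The process $\xi_i:=Y^\tau+X_i-X_i^\tau$ satisfies $\|\xi_i-X_i\|\leq\delta$, and hence $|a(t,\xi_i)-a(t,X_i)|\leq\eps$. By (M4), its conditional law under $Q_i$ given $\cG_\tau$ lies a.s.~in $\cP(\tau,Y,2\eps)$. This set does not depend on $i$, and $Q,Q_1,Q_2$ have the same null sets. Thus $G_1-G_2\leq\gamma(\tau,2\eps)+2\delta$ a.s. By Lemma~\ref{lem:time} and the monotonicity of $\gamma$,
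\[
Q[G_1-G_2]\leq\tfrac12\gamma(s+\vartheta,2\eps)+\tfrac12\gamma(s,2\eps)+2\eps.
\]
By Lemma~\ref{lem:residual}, the two expectations $Q_i[(2-Z_i(\tau))F(X_i)]$ differ by at most $\gamma(s,C\eps)+C\eps$. Inserting both estimates into \eqref{split} proves the claim.
\end{proof}

\subsection{Reading signals from the quadratic variation}\label{sec:read}

Now let $d=1$ and let $\omega$ be a modulus that violates \eqref{C}. We put $\eps_n:=100^{-n}$ and fix $n_0\geq1$ with $\eps_{n_0}\leq\omega(1)$. All indices $m,n$ in this section are at least $n_0$.

\begin{Lemma}\label{lem:scales}
There is a summable positive sequence $(\vartheta_n)$ with $1/2\leq\vartheta_{n+1}/\vartheta_n\leq2$ such that $\delta_n:=\eps_n^2\sqrt{\vartheta_n}$ satisfies
\begin{equation}\label{modsum}
\sum_{n}\eps_n\min\{1,s/\delta_n\}\leq4\,\omega(s)\quad\text{for all $s\geq0$.}
\end{equation}
\end{Lemma}

\begin{proof}
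Let $u_n$ be the smallest number with $\omega(u_n)=\eps_n$. By concavity, $u_{n+1}\leq u_n/100$, and so $\int_{u_{n+1}}^{u_n}s\,\omega(s)^{-4}ds\geq u_n^2/(4\eps_n^4)$. Hence
\[
\vartheta_n:=\sum_m2^{-|n-m|}u_m^2\eps_m^{-4}
\]
is summable and has the required ratios. Moreover $\delta_n\geq u_n$, so that $\eps_n\leq\omega(\delta_n)$.

Let $s>0$. If $\delta_n\leq s$, the $n$-th term in \eqref{modsum} is $\eps_n\leq\omega(s)$. If $\delta_n>s$, it is $s\eps_n/\delta_n\leq s\,\omega(\delta_n)/\delta_n\leq\omega(s)$. At each step, $\eps_n$ decreases and $\eps_n/\delta_n$ increases by a factor of at least $2$. So the terms of either kind sum to at most $2\omega(s)$.
\end{proof}

Choose $h_n\in(\eps_n^2\vartheta_n/3,\,\eps_n^2\vartheta_n]$ such that $2h_n$ is an integer power of $3$. Then
\begin{equation}\label{hratio}
h_{n+1}\leq6\cdot10^{-4}\,h_n.
\end{equation}
Suppose that we are also given integer powers $w_n$ of $3$ with $w_n\geq\vartheta_n$. We refer to the index $n$ as a \emph{link}. A \emph{slot} of this link is a pair $(n,I)$ with $I=[kw_n,(k+1)w_n)$ for some $k\in\mathbb{Z}$. The endpoints of $I$ are multiples of $2h_n$.

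For a slot with $I\subset[0,T]$ and a path $x\in S$, form the vector of increments $x((j+1)h_n)-x(jh_n)$, where $jh_n\in I$. Let $(y_j)$ be its projection onto the Euclidean ball of radius $2\sqrt{w_n}$. The \emph{reading} of the slot is
\[
R_{n,I}(x):=(-1)\vee\bigg(\frac4{\eps_nw_n}\sum_j(-1)^jy_j^2\bigg)\wedge1.
\]
The increment vector is $2\sqrt{w_n/h_n}$-Lipschitz in $x$, and the alternating sum is $4\sqrt{w_n}$-Lipschitz on the ball. As $32/(\eps_n\sqrt{h_n})\leq56/\delta_n$, we get
\begin{equation}\label{lip}
|R_{n,I}(x)-R_{n,I}(\tilde x)|\leq56\min\{1,\|x^t-\tilde x^t\|/\delta_n\}\quad\text{for $t\geq\sup I$.}
\end{equation}
All links can be used at the same time, as we show next. The exponential estimate in the proof is of Hanson--Wright type~\cite{HW} and uses a convex comparison in the spirit of Hajek~\cite{Hajek}.

\begin{Lemma}\label{lem:read}
Let $P$ be a measure on $S$ under which $X$ is a martingale with
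\[
d\langle X\rangle(t)=\Big(1+\sum_n\eps_ns_n(t)\sin(\pi t/h_n)\Big)dt,
\]
where each $s_n$ is a $[-1,1]$-valued process that is constant on the slots of link $n$. Then there are events $V_n$, and for each slot in $[0,T]$ an event on which the slot is called \emph{bad}, with these properties:
\begin{enumerate}[(i)]
\item Outside $V_n$, if $(n,I)$ is not bad and $s_n=z\in\{-1,1\}$ on $I$, then $R_{n,I}(X)=z$.
\item $P(V_n)\leq4T\eps_n^2/\vartheta_n$.
\item Let $M\geq1$. For any $k$ distinct slots of links with $w_n\geq M\vartheta_n$, the probability that all of them are bad is at most $(2e^{96-\sqrt M/4})^k$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Note that $d\langle X\rangle\leq2\,dt$. Put $[t]_n:=h_n\lfloor t/h_n\rfloor$ and $r_n(t):=(-1)^{\lfloor t/h_n\rfloor}$. Let $V_n$ be the event that the sum of the squared increments exceeds $4w_n$ in some slot of link $n$. By It\^o's formula, this sum equals
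\[
\int_Id\langle X\rangle+2\int_I(X(t)-X([t]_n))\,dX(t).
\]
The first term is at most $2w_n$, and the second has variance at most $16h_nw_n$. There are at most $T/w_n$ slots, so Chebyshev's inequality gives $P(V_n)\leq4Th_n/w_n^2$, and (ii) follows.

We call $(n,I)$ bad if $|N_{n,I}|>1/4$, where
\[
N_{n,I}:=\frac2{\eps_nw_n}\int_Ir_n(t)\,(X(t)-X([t]_n))\,dX(t).
\]
Outside $V_n$ the projection has no effect, and $R_{n,I}(X)$ is the truncation of $4(A+N_{n,I})$ with $A:=(\eps_nw_n)^{-1}\int_Ir_n\,d\langle X\rangle$. The constant $1$ contributes nothing to $A$, and link $n$ contributes $2z/\pi$. The links $m>n$ together contribute at most $1/99$ in absolute value.

For $m<n$, the function $s_m(t)\sin(\pi t/h_m)$ is $(\pi/h_m)$-Lipschitz, because $s_m$ jumps only at zeros of the sine. Pairing consecutive intervals of length $h_n$, we see that its integral against $r_n$ over $I$ is at most $\pi w_nh_n/(2h_m)$ in absolute value. By \eqref{hratio},
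\[
zA\geq\frac2\pi-\frac1{99}-\frac\pi2\sum_{j\geq1}\Big(\frac6{100}\Big)^j>\frac12.
\]
This proves (i).

For (iii), attach a sign to each of the $k$ slots. The signed sum of the variables $\sqrt M\,N_{n,I}$ equals $\int_0^TH\,dX$, where
\[
H(t):=\sum_nc_n(t)\,(X(t)-X([t]_n)).
\]
Here $c_n$ is deterministic, with $|c_n|=2\sqrt M/(\eps_nw_n)$ on the chosen slots of link $n$ and $c_n=0$ elsewhere. Let $\mathscr{K}$ be the operator on $L^2[0,T]$ with kernel $\sum_nc_n(t)\mathbf{1}_{[[t]_n,t]}(s)$. Its operator norm is at most $\sum_nh_n\sup|c_n|\leq2\sum_n\eps_n\leq2/99$. By \eqref{hratio}, $h_m\wedge h_n\leq2^{-|m-n|}\sqrt{h_mh_n}$. Hence the eigenvalues $\mu_j$ of $\mathscr{K}\mathscr{K}^*$ satisfy $\mu_j\leq1/32$ and
\[
\sum_j\mu_j\leq\int_0^T\sum_{m,n}|c_mc_n|\,(h_m\wedge h_n)\,dt\leq3\sum_nh_n\int_0^Tc_n^2\,dt\leq12k.
\]

Let $W'$ be an independent Brownian motion. Then $\bar X:=X+\int_0^\cdot(2-d\langle X\rangle/dt)^{1/2}dW'$ has the increments of a Brownian motion with variance parameter $2$, and its conditional mean given $X$ is $X$. Define $\bar H$ like $H$, with $\bar X$ in place of $X$. This is a centered Gaussian element of $L^2[0,T]$ with covariance $2\mathscr{K}\mathscr{K}^*$. By Jensen's inequality,
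\[
E\Big[e^{4\int_0^TH^2dt}\Big]\leq E\Big[e^{4\int_0^T\bar H^2dt}\Big]=\prod_j(1-16\mu_j)^{-1/2}\leq e^{16\sum_j\mu_j}\leq e^{192k}.
\]
The stochastic exponential of $2\int H\,dX$ has mean at most $1$. The Cauchy--Schwarz inequality therefore gives
\[
E\Big[e^{\int_0^TH\,dX}\Big]\leq E\Big[e^{2\int_0^TH^2d\langle X\rangle}\Big]^{1/2}\leq e^{96k}.
\]
If all $k$ slots are bad, then $\int_0^TH\,dX>k\sqrt M/4$ for one of the $2^k$ choices of signs. Markov's inequality yields (iii).
\end{proof}

\subsection{Relaying a sign through noisy links}\label{sec:relay}

This section is combinatorial. We fix $p\in(0,1/108]$. In each slot, one number in $[-1,1]$ is sent and one is received. Some slots are bad. In a slot that is not bad, a sent value $\pm1$ is received correctly.

An \emph{iterated median} is a function built from coordinates by repeatedly taking the median of three terms. A single coordinate is allowed. Every iterated median is $1$-Lipschitz for the maximum norm.

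\begin{Definition}
Consider consecutive links $n',\dots,n''$. Let $w$ be an integer power of $3$ and let $\Delta$ be a positive integer multiple of $w$. A \emph{scheme} with \emph{period} $w$ and \emph{delay} $\Delta$ consists of one \emph{transmission} for each $k\in\mathbb{Z}$. The $k$-th transmission uses finitely many slots of these links within the time window $[kw,kw+\Delta]$, and no slot is used by two transmissions. Within one transmission:
\begin{enumerate}[(i)]
\item every slot of link $n''$ sends the same number, called the \emph{input};
\item every slot of a link $n<n''$ sends a fixed iterated median of values received in slots of link $n+1$ that have ended when it begins;
\item the \emph{output} is a fixed iterated median of values received in slots of link $n'$.
\end{enumerate}
The scheme has \emph{risk} $q$ if each transmission has a family $\mathscr{A}$ of sets of its slots, with $\sum_{A\in\mathscr{A}}p^{\#A}\leq q$, such that the output equals the input whenever the input is $\pm1$ and no $A\in\mathscr{A}$ consists entirely of bad slots.
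\end{Definition}

\begin{Lemma}\label{lem:relay}
Any consecutive links $n',\dots,n''$ admit a scheme with risk $6p$ and delay at most $155L$, where $L:=w_{n'}+\dots+w_{n''}$.
\end{Lemma}

\begin{proof}
A single link $n$ has a scheme with period $w_n$, delay $w_n$, and risk $p$. We combine schemes by two operations.

\emph{Concatenation.} Take two schemes with the same period $w$ on adjacent intervals of links, and let the one with the larger indices have delay $\Delta$. We feed the output of its $k$-th transmission into transmission $k+\Delta/w$ of the other. The delays add. Taking the union of the two families shows that the risks add as well.

\emph{Tripling.} Given a scheme with period $w$, delay $\Delta$, and risk $q$, run the transmissions $3k$, $3k+1$, $3k+2$ with the same input and take the median of their outputs. The new period is $3w$. The new delay is $\Delta+2w$ rounded up to a multiple of $3w$, which is at most $\Delta+4w$. The median is correct if two outputs are. So we may take as new family all unions $A\cup A'$, where $A$ and $A'$ belong to two different ones among the three transmissions. These unions are disjoint, and the new risk is $3q^2$.

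In particular, concatenating at most six schemes of risk $p$ and tripling the result gives risk $108p^2\leq p$.

Now let $w$ run upwards through the powers of $3$, beginning with $\min_nw_n$. At stage $w$, the links with $w_n\leq w$ will be partitioned into $m(w)$ intervals, called blocks. Each block carries a scheme with period $w$ and risk $p$. At the first stage, the blocks are single links. Let $l(w)$ be the number of links with $w_n>w$.

If $l(w)=0$ and $m(w)\leq6$, we concatenate all blocks and stop. Otherwise, the blocks form at most $l(w)+1$ maximal runs of adjacent blocks. We cut each run into groups of six, the last group possibly being smaller. We concatenate and triple each group, and add the links with $w_n=3w$ as new blocks.

If $l(w)\geq1$, this gives $m(3w)\leq m(w)/6+2l(w)+1$. If $l(w)=0$, then $m(w)\geq7$ and $m(3w)=\lceil m(w)/6\rceil$. In both cases,
\[
m(3w)\leq\tfrac27m(w)+3l(w).
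\]
Since $l(w)=0$ for large $w$, the procedure stops. Let $\Sigma$ be the sum of $w\,m(w)$ over all stages. Its first term is at most $L$, and $\sum_ww\,l(w)\leq L/2$. Hence $\Sigma\leq L+\frac67\Sigma+\frac92L$, that is, $\Sigma\leq\frac{77}2L$. At stage $w$ there are at most $m(w)$ triplings, so the final delay is at most $L+4\Sigma\leq155L$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:unique}}

We read Proposition~\ref{prop:recursion} as a random walk in time that makes one step per scale.

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
By (M1) and (M2), solutions exist, and it suffices to prove uniqueness for $b=0$. Since $\omega(s)\geq\omega(1)s$ on $[0,1]$, replacing $\omega(s)$ by $\omega(s)+s$ preserves \eqref{C}. So Section~\ref{sec:compare} applies. Put
\[
\eps_n:=\eps_*K^{-n},\qquad\delta_n:=\omega^{-1}(\eps_n),\qquad\vartheta_n:=c\,\delta_n^2/\eps_n^4.
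\]
We have $\int_{\delta_{n+1}}^{\delta_n}s\,\omega(s)^{-4}ds\leq K^4\delta_n^2/\eps_n^4$, so \eqref{C} implies $\sum_n\vartheta_n=\infty$.

Let $\chi_1,\chi_2,\dots$ be independent, each equal to $1$ with probability $1/4$ and to $0$ otherwise. Proposition~\ref{prop:recursion} states that
\[
\gamma(s,\eps_n)\leq E[\gamma(s+\chi_n\vartheta_n,\eps_{n-1})]+K\eps_n
\]
for all $s\geq0$ and $n\geq1$. We iterate from $n=N$ down to $n=j+1$ and use $\gamma(s,\eps_j)\leq\mathbf{1}_{\{s<T\}}\leq e^{T-s}$. This gives
\[
\gamma(0,\eps_N)\leq e^T\prod_{n=j+1}^N\Big(1-\frac{1-e^{-\vartheta_n}}4\Big)+K\eps_j.
\]
The product tends to $0$ as $N\to\infty$. Letting $j\to\infty$ afterwards, we find that $\gamma(0,\eps)\to0$ as $\eps\downarrow0$. Two solutions for $(a,0)$ from $(r,x)$ lie in $\cP(r,x,\eps)$ for every $\eps$. They therefore give the same integral to every $1$-Lipschitz $F:S\to[0,1]$, and so they coincide.

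If $b(t,\cdot)$ is continuous for all $t$, then (M3) and uniqueness show that $(r,x)\mapsto P_{r,x}$ is weakly continuous. This gives Borel measurability and the Feller property. The Markov property follows from (M4) and uniqueness.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:nonunique} and Corollary~\ref{cor}}

\begin{proof}[Proof of Theorem~\ref{thm:nonunique}]
We use the notation of Section~\ref{sec:read} for the modulus $\omega/22400$, which also violates \eqref{C}.

\emph{The coefficient.} For $i\in\mathbb{N}$ let $p_i:=2^{-i}/108$, and choose $M_i\geq1$ with $2e^{96-\sqrt{M_i}/4}\leq p_i$. Since $(\vartheta_n)$ is summable, there are $n_0\leq n_1<n_2<\cdots$ such that
\[
\sum_{n\geq n_1}\eps_n\leq\eta\qquad\text{and}\qquad930\,M_i\sum_{n\geq n_i}\vartheta_n\leq2^{-i}T\quad\text{for all $i$.}
\]
The links $n_i\leq n<n_{i+1}$ form the $i$-th \emph{section}. For these links, let $w_n$ be the power of $3$ in $[M_i\vartheta_n,3M_i\vartheta_n)$. The links $n<n_1$ are not used.

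Lemma~\ref{lem:relay}, applied with $p=p_i$, gives a scheme for the $i$-th section with risk $6p_i$ and delay at most $2^{-i-1}T$. Its period does not exceed its delay. Hence the window of one of its transmissions lies in $[2^{-i}T,2^{1-i}T]$, and we keep only this transmission.

For a path $x\in S$, we take $R_{n,I}(x)$ as the value received in the slot $(n,I)$. Let $g_i(x)$ be the resulting output of section $i$, and use $g_{i+1}(x)$ as the input of section $i$. Let $s_n(t,x)$ be the value sent in the slot of link $n$ that contains $t$, and $s_n(t,x):=0$ if this slot is not used.

These definitions are not circular. The function $g_i$ is an iterated median of readings of link $n_i$, so it is Lipschitz and depends only on the path up to time $2^{1-i}T$. In a used slot, $s_n(t,\cdot)$ is an iterated median of readings of link $n+1$ that are complete at time $t$. We set
\begin{equation}\label{coefficient}
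a(t,x):=1+\sum_{n\geq n_1}\eps_n\,s_n(t,x)\sin(\pi t/h_n).
\end{equation}
Then $|a-1|\leq\eta$. By \eqref{lip} and \eqref{modsum},
\[
|a(t,x)-a(t,y)|\leq5600\sum_{n\geq n_1}\eps_{n+1}\min\{1,\|x^t-y^t\|/\delta_{n+1}\}\leq\omega(\|x^t-y^t\|).
\]
Each term in \eqref{coefficient} depends only on $(t,x^t)$ and is Lipschitz in $x$. It is also Lipschitz in $t$, since the sine vanishes at the ends of the slots. The series converges uniformly, so $a$ is uniformly continuous for $d_S$.

\emph{Two solutions.} For $j\in\mathbb{N}$ and $z\in\{-1,1\}$, define $a_{j,z}$ like $a$, but with the constant $z$ as the input of section $j$. This changes only the term $n=n_{j+1}-1$ in \eqref{coefficient}, so $a_{j,z}\to a$ uniformly as $j\to\infty$. By (M1), there is a solution $P_{j,z}$ for $(a_{j,z},0)$ from $(0,0)$, and Lemma~\ref{lem:read} applies to it.

By part (iii) of that lemma, any set $A$ of slots of section $l$ is entirely bad with probability at most $p_l^{\#A}$. Hence, with probability at least $1-6p_l$, no member of the family $\mathscr{A}$ of section $l$ is entirely bad. Let $i\leq j$. If this happens for all $l\in\{i,\dots,j\}$ and no $V_n$ with $n\geq n_i$ occurs, then $z=g_j=g_{j-1}=\dots=g_i$. Therefore
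\[
P_{j,z}(g_i\neq z)\leq q_i:=6\sum_{l\geq i}p_l+4T\sum_{n\geq n_i}\frac{\eps_n^2}{\vartheta_n}.
\]
The last series converges because $\vartheta_{n+1}\geq\vartheta_n/2$, and so $q_i\to0$.

By (M3), the sequence $(P_{j,z})_j$ has a limit point $P_z$, which is a solution for $(a,0)$ from $(0,0)$. The set $\{g_i=z\}$ is closed, so
\begin{equation}\label{separate}
P_z(g_i=z)\geq1-q_i\quad\text{for all $i$.}
\end{equation}
Along a subsequence on which $q_i$ is summable, $g_i\to z$ holds $P_z$-a.s.~for both values of $z$. The event that this subsequence converges to $1$ belongs to $\cF_t$ for every $t>0$. This proves (i).

\emph{Discontinuity.} Let $r>0$. Only finitely many links are used during $[r,T]$, so $a(t,\cdot)^{1/2}$ is Lipschitz uniformly in $t\geq r$. Hence the solution $P_{r,x}$ from $(r,x)$ is unique. Choose $i$ with $q_i\leq1/4$, and put $g:=g_i$ and $u(r,x):=P_{r,x}[g]$. By (M4) and \eqref{separate},
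\[
z\,P_z[u(r,X)]=z\,P_z[g]\geq\tfrac12\quad\text{for all $r>0$ and $z\in\{-1,1\}$.}
\]
As $r\downarrow0$, we have $(r,X)\to(0,0)$ a.s.~under both measures. If $u$ had a limit $\ell$ at $(0,0)$, dominated convergence would give both $\ell\geq1/2$ and $\ell\leq-1/2$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Under \eqref{C}, Theorem~\ref{thm:unique} gives (i) and (ii), and shows that there is only one diffusion. The result quoted in Section~\ref{sec:mild} then gives (iii) and the uniqueness of the mild solution.

If \eqref{C} fails, take $a$ and $g$ from Theorem~\ref{thm:nonunique}, with $b=0$ and $f=0$. Statement (i) fails by the first part of that theorem. By its second part, $(r,x)\mapsto P_{r,x}[g]$ is discontinuous at $(0,0)$ for every diffusion. So (ii) and (iii) fail too.
\end{proof}

\begin{Remark}\label{rem:delay}
If \eqref{C} fails, uniqueness in law also fails for an autonomous delay equation
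\[
dX(t)=\tilde a(X_t)^{1/2}\,dW(t),\qquad X_t:=X(t+\cdot)\in C([-2T,0],\R),
\]
where $\tilde a$ has modulus $\omega$ and values in $[1-\eta,1+\eta]$. The reason is that the initial segment can serve as a clock.

Indeed, take $a$ from \eqref{coefficient} for the modulus $\omega_0:=\omega/3$, where we may assume $2\eta\leq\omega_0(1)$. As $a$ is uniformly continuous in $t$, uniformly in $x$, there is a continuous $\psi$ with $\psi(0)=0$, $\psi(s)\geq s^{1/3}$, and $|a(t,x)-a(t',x)|\leq\omega_0(\psi(|t-t'|))$. Extend each path with $x(0)=0$ by $x(s):=\psi((-T-s)^+)$ for $s\in[-2T,0]$. Let $\Gamma$ be the set of all $(t,x)$ such that $x(0)=0$ and $|x(s)-x(s')|\leq|s-s'|^{1/3}$ on $[0,t]$.

For $(t,x),(t',y)\in\Gamma$ with $t\leq t'$, let $v$ be the distance between the segments $x_t$ and $y_{t'}$. Evaluating both at $-T-t'$ gives $v\geq\psi(t'-t)$. Hence $\|x^t-y^t\|\leq v+(t'-t)^{1/3}\leq2v$, and
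\[
|a(t,x)-a(t',y)|\leq\omega_0(2v)+\omega_0(v)\leq\omega(v).
\]
So $\tilde a(x_t):=a(t,x)$ is well-defined for $(t,x)\in\Gamma$ and has modulus $\omega$. By McShane's extension theorem and truncation, it extends to all segments with the same modulus and the same bounds.

The measures $P_{\pm1}$ solve the delay equation until $(t,X)$ leaves $\Gamma$. This time is a.s.~positive, because the paths are H\"older continuous of order $2/5$. Beyond it we continue with a measurable selection of solutions~\cite[Sections 6.1 and 12.1]{SV}. The resulting laws remain mutually singular, since $P_1$ and $P_{-1}$ are separated by an event that depends only on the germ of the path at $0$.
\end{Remark}

\end{document}
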